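\documentclass[reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CA}{\mathcal{A}}

\begin{document}

\title[Torus fibers that are only stably displaceable]
{Non-displaceable but stably displaceable\\
Lagrangian torus fibers in\\ Fano toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every sufficiently large dimension there is a Fano
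toric manifold $X$ with a Lagrangian torus fiber $L$ such that no
Hamiltonian diffeomorphism displaces $L$, although $L\times S^1$ is
displaceable in $X\times T^*S^1$. Consequently the non-displaceable
torus fibers cannot be characterized by any version of Floer
cohomology that obeys a K\"unneth formula, whatever the coefficients
or deformations. The manifold is a $\PP^3$-bundle over a projective
space, and the fibers in question fill a segment of its moment polytope.

For the rigidity we show that the Floer complex of a fiber, taken with
independent holonomies on its two sides, has a Hamiltonian invariant
class in a Grothendieck group, even where its cohomology vanishes. This
class detects the intersection form of a smooth level set of the
leading term of the Landau--Ginzburg superpotential. For the stable
displacement we write down a Hamiltonian, which exploits the failure of
the Borsuk--Ulam theorem for the cyclic group of order six.
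\end{abstract}

\maketitle

\section{Introduction}

Since Floer's work \cite{Fl1}, the main way to prove that a Lagrangian
submanifold meets all of its Hamiltonian images has been to show that
its Floer cohomology is non-zero. The torus fibers of toric manifolds
are the standard test of this method. Cho \cite{Cho} treated the
Clifford torus. Cho and Oh \cite{CO} classified the holomorphic discs
on an arbitrary fiber, and showed in the Fano case that Floer
cohomology is governed by the critical points of the mirror
superpotential. Fukaya, Oh, Ohta and Ono \cite{FOOO1,FOOO2} removed the
Fano hypothesis and found further non-displaceable fibers by bulk
deformations, and Woodward \cite{Wo} gave a gauged version of the
theory. In the opposite direction, McDuff \cite{Mc} and Abreu, Borman
and McDuff \cite{ABM} displaced many fibers by probes. The question
behind all of this work is whether some sufficiently general Floer
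cohomology detects exactly the non-displaceable fibers.

We show that the answer is no, for a reason which does not depend on
the version of Floer cohomology. A compact set $K\subset X$ is
\emph{displaceable} if some compactly supported Hamiltonian
diffeomorphism moves it off itself. Following Entov and Polterovich
\cite{EP}, it is \emph{stably displaceable} if $K\times S^1$ is
displaceable in $X\times T^*S^1$, where $S^1$ is the zero section. Any
obstruction to displacement which survives the product with
$S^1\subset T^*S^1$, as Floer cohomology does by the K\"unneth formula,
vanishes on stably displaceable sets.

\begin{theorem}[Main theorem]\label{main}
For every sufficiently large $n$ there are a Fano toric manifold $X$ of
complex dimension $n$, a toric K\"ahler form on $X$, and a segment in
the interior of the moment polytope, such that each fiber $L$ over the
segment has the following two properties.
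\begin{enumerate}
\item $\phi(L)\cap L\neq\emptyset$ for every Hamiltonian diffeomorphism
$\phi$ of $X$.
\item $L\times S^1$ is displaceable in $X\times T^*S^1$.
\end{enumerate}
One can take for $X$ the bundle of lines in
$\CO\oplus\CO(-e)\oplus\CO(-3)\oplus\CO(-6)$ over $\PP^{n-3}$, where
$e\in\{2,4\}$ is chosen so that $6$ does not divide $n-e-5$.
\end{theorem}

In particular these fibers are not heavy, since heavy sets are stably
non-displaceable \cite{EP}. Also, the product of $L$ with the equator
of a sufficiently large sphere is a displaceable fiber of $X\times S^2$.

Some sets with properties (1) and (2) were known before: a pair of
parallel circles near the equator of $S^2$, by an argument of
Polterovich (see \cite[Example 6.3.C]{P}, \cite[Lemma 1.11]{MS}), and
balls of intermediate size in $\PP^n$ \cite[\S1.7.1]{EP}. The closest
earlier result is that of Mak and Smith \cite{MS}, developed further by
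Polterovich and Shelukhin \cite{PS}. They use Floer theory in symmetric
products to prove that certain \emph{disconnected} Lagrangians in
$S^2\times S^2$ are non-displaceable, although each component is
displaceable. To our knowledge no single Lagrangian torus with both
properties was known in any symplectic manifold.

Our proof of (1) uses only strips and the discs classified in
\cite{CO}. Give the two copies of $L$ independent holonomies $x$ and
$y$. The Floer differential then squares to $W(x)-W(y)$, where $W$ is
the superpotential. This goes back to Oh \cite{Oh1} and is the basis of
the mirror functor of Cho, Hong and Lau \cite{CHL}. If $W$ has no
critical points, this matrix factorization is contractible, and the
cokernel of its differential is a vector bundle on the hypersurface
$W(x)=W(y)$. Homotopy equivalence forgets this bundle. We show that a
Hamiltonian isotopy nevertheless preserves its stable class, because
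the isotopy can be cut into steps whose Hofer norms are small compared
with the area of every disc. For a small isotopy the class is that of
the diagonal $x=y$, and for a displacing one it is zero. This gives an
obstruction to displacing a fiber of any Fano toric manifold
(Theorem \ref{obstruction}), and a simple lattice criterion
(Theorem \ref{lattice}).

Other $K$-theoretic refinements of Floer theory, namely Whitehead and
Reidemeister torsion, are due to Sullivan \cite{Su}, Abouzaid and Kragh
\cite{AK} and Charette \cite{Ch}. The idea of drawing cohomological
consequences from the triviality of a diagonal class is that of Bloch
and Srinivas \cite{BS}.

The proof of (2) is elementary. Near our fiber, $X$ is a flat
$\CC^2$-bundle with holonomy $\ZZ/6$, and we would like to translate
along a section of it. A section with no zeros varies too quickly for
the resulting isotopy to stay in the local model. We use a slowly
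varying section that does have zeros, and spend the extra circle on
removing the intersections near these zeros. The construction is a
Lagrangian suspension, as in Polterovich's example, and it was
suggested by Mather's mapping torus trick \cite{Ma}. It needs equivariant
maps from spheres of arbitrarily high dimension to $S^3$. These exist,
by an idea of Conner and Floyd \cite{CF}, because $6$ is not a prime
power.

Sections \ref{sec:toric} to \ref{sec:lattice} contain the obstruction,
and sections \ref{sec:spheres} and \ref{sec:stable} the stable
displacement. The two are combined in section \ref{sec:examples}.

\section{Fano toric manifolds and their torus fibers}\label{sec:toric}

Let $(X,\omega,J_0)$ be a compact toric K\"ahler manifold of complex
dimension $n\geq2$. Its moment polytope is
$$
P=\{u\mid \ell_j(u):=\langle u,v_j\rangle-\lambda_j\geq0,\ j=1,\dots,m\},
$$
where the $v_j$ are primitive vectors of a lattice $N\cong\ZZ^n$. We
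identify the circle with $\RR/\ZZ$, so that the moment map of $\CC$ is
$\pi|z|^2$. \emph{We assume throughout that $(X,J_0)$ is Fano}, but the
class of $\omega$ is arbitrary. Fix an interior point $u$ of $P$, let
$L=L(u)$ be the fiber over it, and write $\ell_j=\ell_j(u)$. We identify
$H_1(L;\ZZ)$ with $N$ and give $L$ its standard spin structure. The
Maslov index is denoted by $\mu$.

\begin{theorem}[Cho--Oh {\cite[\S\S5--10]{CO}}]\label{discs}
The group $\pi_2(X,L)$ has a basis $\beta_1,\dots,\beta_m$ with
$\mu(\beta_j)=2$, $\partial\beta_j=v_j$ and $\omega(\beta_j)=\ell_j$.
Every $J_0$-holomorphic disc of Maslov index two with boundary on $L$
is Fredholm regular and lies in one of these classes. Through each
point of $L$ there passes exactly one such disc in each class, up to
reparametrization, and it counts with sign $+1$.
\end{theorem}

Let $\TT=\operatorname{Hom}(N,\CC^*)$, and let $x^v$ be the character
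of $\TT$ given by $v\in N$.

\begin{definition}
Put $\ell=\min_j\ell_j$. The facets with $\ell_j=\ell$ are the
\emph{nearest facets} to $u$. The \emph{leading potential} of $L$ is
$$
W_u:\TT\to\CC,\qquad W_u(x)=\sum_{j:\,\ell_j=\ell}x^{v_j}.
$$
\end{definition}

The next four sections are devoted to the following two theorems.

\begin{theorem}[Obstruction theorem]\label{obstruction}
Suppose that $L(u)$ is displaceable. Then for every regular value $c$ of
$W_u$, the intersection form on $H_{n-1}(W_u^{-1}(c);\QQ)$ is zero.
\end{theorem}

\begin{theorem}[Lattice criterion]\label{lattice}
Suppose that $u$ has exactly $n$ nearest facets, and that their normals
$v_1,\dots,v_n$ are linearly independent. Suppose that $N$ contains a
vector $\sum_{j=1}^n\alpha_jv_j$ such that none of the numbers
$$
\alpha_1,\ \dots,\ \alpha_n,\ \alpha_1+\dots+\alpha_n
$$
is an integer. Then $L(u)$ is not displaceable.
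\end{theorem}

We begin with two preparations for Theorem \ref{obstruction}. The
triple $(X,\omega,L)$ is obtained by symplectic reduction from $\CC^m$
and the torus $\{\pi|z_j|^2=\ell_j\}$, so it depends smoothly on
$(\ell_1,\dots,\ell_m)$. Displaceability is an open condition on this
vector. We may therefore replace it by a nearby rational vector with
the same set of minimal entries, and then rescale $\omega$. This does
not change $W_u$. So \emph{until the end of section
\ref{sec:diagonal} we assume that all $\ell_j$ are integers}.

The second preparation allows us to use the analysis of the monotone
case.

\begin{lemma}\label{aux}
There are a K\"ahler form $\omega'$ on $(X,J_0)$ and a number
$\lambda>0$ such that $\omega'=\omega$ near $L$, and
$\omega'(\beta)=\lambda\mu(\beta)/2$ for all $\beta\in\pi_2(X,L)$.
\end{lemma}

\begin{proof}
Since $X$ is Fano, for large $\lambda$ the polytope
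$\{\langle\,\cdot\,,v_j\rangle\geq\ell_j-\lambda\}$ has the same fan as
$P$ and contains the origin in its interior. Let $\omega_1$ be a toric
K\"ahler form with this polytope. After pulling it back by an element
of the complex torus, we may assume that $L$ is its fiber over the
origin. Then $\omega_1(\beta_j)=\lambda-\ell_j$. On the open orbit
$\omega_1=dd^c\psi$, where $\psi$ is invariant, proper, strictly convex
in logarithmic coordinates, and takes its minimum value $0$ exactly on
$L$.

Choose a smooth convex function $\chi$ which vanishes near $0$ and has
$\chi'(t)=1$ for $t\geq1$. Then $\chi\circ\psi-\psi$ is constant near the
toric boundary, and its differential vanishes along $L$. The form
$\omega_2=\omega_1+dd^c(\chi\circ\psi-\psi)$ is therefore smooth on $X$
and takes the same values as $\omega_1$ on $\pi_2(X,L)$. It is
semipositive and vanishes near $L$. Take $\omega'=\omega+\omega_2$.
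\end{proof}

\section{Normed matrix factorizations}\label{sec:mf}

This section is pure algebra. Let $R_0$ be the coordinate ring of
$\TT\times\TT$, with variables $(x,y)$, and put
$$
R=R_0[[T]],\qquad A=R[T^{-1}].
$$
The ring $A$ is complete for the non-archimedean norm
$|a|=\exp(-\operatorname{ord}_Ta)$. Set
\begin{equation}\label{eq:f}
f=\sum_{j=1}^mT^{\ell_j}(x^{v_j}-y^{v_j}),\qquad B=A/fA,
\end{equation}
so that $|f|=e^{-\ell}$. We write $G_0$ for the Grothendieck group of
finitely generated modules, and $K_0$ for that of finitely generated
projective modules.

\begin{lemma}\label{stablyfree}
Every finitely generated projective $A$-module is stably free.
\end{lemma}

\begin{proof}
We use three standard facts, for which see \cite[Chapter II]{We}. Since
$R_0$ is a Laurent polynomial ring over a field, $K_0(R_0)=\ZZ$. Since
$R$ is $T$-adically complete, $K_0(R)=K_0(R_0)$. Since $R$ is regular
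Noetherian, $K_0(R)\to K_0(A)$ is onto.
\end{proof}

A \emph{factorization} is a finitely generated free $\ZZ/2$-graded
$A$-module $C=C_0\oplus C_1$ with an odd endomorphism $d$ such that
$d^2=f$. Note that $d$ is injective. It is \emph{normed} if it is given
a homogeneous basis $\{\gamma\}$ and positive numbers $\|\gamma\|$. We
then put $\|\sum a_\gamma\gamma\|=\max|a_\gamma|\,\|\gamma\|$, and give
linear maps their operator norms.

\begin{definition}
The \emph{class} of a factorization is
$$
\kappa(C)=[C_0/dC_1]\in G_0(B)/\ZZ[B].
$$
\end{definition}

Let $C[1]$ be $C$ with the opposite grading and differential $-d$. The
exact sequence
$$
0\to C_1/dC_0\stackrel{d}{\to}C_0/fC_0\to C_0/dC_1\to0
$$
shows that $\kappa(C[1])=-\kappa(C)$. An even map $\Phi:C\to C'$ with
$d'\Phi=\Phi d$ is called a \emph{chain map}. Its cone is
$C'\oplus C[1]$ with the differential
$$
D=\begin{pmatrix}d'&\Phi\\0&-d\end{pmatrix}.
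$$
All differentials are injective, so the snake lemma gives
\begin{equation}\label{eq:cone}
\kappa(\operatorname{Cone}\Phi)=\kappa(C')-\kappa(C).
\end{equation}

A contractible factorization can have non-zero class. The following
lemma says that its contractions must then be large.

\begin{lemma}\label{smallcontraction}
Let $C$ be a normed factorization. If there is an odd map $h$ with
$dh+hd=1$ and $\|h\|<e^{\ell/2}$, then $\kappa(C)=0$.
\end{lemma}

\begin{proof}
Consider the endomorphism $E=dh$ of $C_0$. We have
$E^2=d(1-dh)h=E-fh^2$, that is,
$$
(2E-1)^2=1-4fh^2 .
$$
Since $\|fh^2\|<1$, the binomial series $S=(1-4fh^2)^{-1/2}$ converges.
It commutes with $E$, and $S\equiv1$ modulo $f$. Hence
$$
E'=\tfrac12\bigl(1+(2E-1)S\bigr)
$$
is an idempotent with $E'\equiv E$ modulo $f$.

Clearly $EC_0+fC_0\subset dC_1$. The reverse inclusion holds because
$dc=E\,dc+f\,hc$ for $c\in C_1$. Therefore
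$$
C_0/dC_1=C_0/(E'C_0+fC_0)\cong Q/fQ,\qquad Q=(1-E')C_0 .
$$
The $A$-module $Q$ is projective, and Lemma \ref{stablyfree} gives
$[Q/fQ]\in\ZZ[B]$.
\end{proof}

For $\epsilon\geq0$, we call two normed factorizations
\emph{$\epsilon$-equivalent} if there are chain maps $\Phi:C\to C'$ and
$\Psi:C'\to C$, and odd maps $K$ and $K'$, all four of norm at most
$e^\epsilon$, such that
$$
\Psi\Phi-1=dK+Kd,\qquad \Phi\Psi-1=d'K'+K'd' .
$$

\begin{prop}\label{invariance}
If $C$ and $C'$ are $\epsilon$-equivalent and $\epsilon<\ell/6$, then
$\kappa(C)=\kappa(C')$.
\end{prop}

\begin{proof}
On the cone of $\Phi$, a direct calculation gives
$$
Dh_0+h_0D=U,\quad\text{where}\quad
h_0=\begin{pmatrix}-K'&0\\ \Psi&K\end{pmatrix},\quad
U=\begin{pmatrix}1&\Phi K-K'\Phi\\0&1\end{pmatrix}.
$$
Since $D^2$ is a scalar, $U$ commutes with $D$. Moreover $U$ is
invertible and $\|U^{-1}\|\leq e^{2\epsilon}$. Thus $h=U^{-1}h_0$
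satisfies $Dh+hD=1$ and $\|h\|\leq e^{3\epsilon}<e^{\ell/2}$. Now apply
Lemma \ref{smallcontraction} and \eqref{eq:cone}.
\end{proof}

\section{The Floer complex with two holonomies}\label{sec:floer}

We use the usual Floer complex of \cite{Oh1} and \cite[\S4]{CO}, with
local coefficients; see also \cite[\S2]{Sh} for local systems and for
the square of the differential. We recall the construction in order to
fix the coefficients and the norms.

Let $\CJ$ be a contractible neighborhood of $J_0$ consisting of almost
complex structures that are tamed by both $\omega$ and the form
$\omega'$ of Lemma \ref{aux}. For $J\in\CJ$, every non-constant
$J$-holomorphic sphere, or disc with boundary on $L$, has positive
$\omega'$-area. Hence
\begin{equation}\label{eq:positive}
\text{every bubble has Maslov index at least two.}
\end{equation}

Let $H:[0,1]\times X\to\RR$ be a Hamiltonian, with
$\iota_{X_H}\omega=-dH$. We call $H$ \emph{non-degenerate} if its
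time-one map takes $L$ to a submanifold transverse to $L$. Then there
are finitely many \emph{chords}, that is, orbits $\gamma:[0,1]\to X$
with both ends on $L$. For a generic path $J_t$ in $\CJ$ which equals
the standard complex structure at $t=0$ and $t=1$, consider the strips
\begin{equation}\label{eq:floer}
\partial_sv+J_t(\partial_tv-X_H)=0,\qquad v(s,0),\ v(s,1)\in L,
\end{equation}
from a chord $\gamma$ at $s=-\infty$ to a chord $\gamma'$ at $s=+\infty$.

Since $X$ is simply connected, the space of paths with ends on $L$ is
connected. For each chord choose a homotopy $c_\gamma$ in this space
from a fixed constant path to $\gamma$, and put
$$
\CA(\gamma)=\int_0^1H_t(\gamma(t))\,dt-\omega(c_\gamma).
$$
A strip $v$ closes up, using $c_\gamma$ and the reverse of
$c_{\gamma'}$, to a loop of paths $\widehat v$. It determines a class
in $\pi_2(X,L)$, so $\omega(\widehat v)\in\ZZ$. The ends of the paths
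trace out two classes $\partial_0\widehat v,\partial_1\widehat v\in N$.
The energy of $v$ is
\begin{equation}\label{eq:energy}
\omega(\widehat v)+\CA(\gamma)-\CA(\gamma')\geq0 .
\end{equation}

Let $CF(H)$ be the free $A$-module on the chords, graded by the parity
of the index and normed by $\|\gamma\|=e^{\CA(\gamma)}$. Define
\begin{equation}\label{eq:d}
d\gamma=\sum_v\pm\,T^{\omega(\widehat v)}\,
x^{\partial_0\widehat v}\,y^{-\partial_1\widehat v}\,\gamma',
\end{equation}
where $v$ runs over the strips of index one that start at $\gamma$,
modulo translation.

\begin{prop}\label{floer}
$CF(H)$ is a normed factorization. If $H$ and $H'$ are non-degenerate
and $\sup|H-H'|\leq\epsilon$, then $CF(H)$ and $CF(H')$ are
$2\epsilon$-equivalent, for any choices of the auxiliary data.
\end{prop}

\begin{proof}
Transversality is achieved by perturbing the almost complex structure
over the interior of the strip \cite{FHS}. As in \cite{HS}, we may also
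assume that no $J_t$-holomorphic sphere of Chern number one passes
through a point $\gamma(t)$. By \eqref{eq:positive}, bubbling lowers the
total index of the remaining strips by at least two. So no bubbling
occurs in index one, and there are finitely many strips of index one
below each energy level. By \eqref{eq:energy}, the coefficients of $d$
lie in $A$.

In index two, the only possible bubbling is that of a $J_0$-holomorphic
disc of Maslov index two, attached to a constant strip along $t=0$ or
$t=1$. A disc in the class $\beta_j$ contributes $T^{\ell_j}x^{v_j}$ in
the first case, and $T^{\ell_j}y^{v_j}$ with the opposite sign in the
second. Theorem \ref{discs} then gives $d^2=f$. (The overall sign of $f$
depends on conventions and plays no role.)

Let $\Phi$ and $\Psi$ be the continuation maps. They count solutions of
\eqref{eq:floer} for the Hamiltonians $H+\varrho(s)(H'-H)$, where
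$\varrho$ goes monotonically from $0$ to $1$, or from $1$ to $0$. We use
the weights of \eqref{eq:d}, and domain dependent almost complex
structures in $\CJ$ that are standard along the boundary. The
homotopies $K$ and $K'$ come from the usual one-parameter families, in
which $\varrho$ has total variation at most two. By
\eqref{eq:positive} there is no bubbling in any of the moduli spaces of
dimension at most one that occur here, so the usual identities hold.
For all of these equations the energy estimate reads
$$
\omega(\widehat v)+\CA(\gamma)-\CA(\gamma')\geq-2\epsilon,
$$
which says that $\|T^{\omega(\widehat v)}\gamma'\|\leq
e^{2\epsilon}\|\gamma\|$. So the four maps have norm at most
$e^{2\epsilon}$.
\end{proof}

\begin{corollary}\label{kappaL}
The class $\kappa(L):=\kappa(CF(H))$ does not depend on $H$. If $L$ is
displaceable, then $\kappa(L)=0$.
\end{corollary}

\begin{proof}
Non-degenerate Hamiltonians are dense. Hence any two are joined by a
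finite sequence of non-degenerate ones in which neighbors differ by
less than $\ell/12$. Apply Propositions \ref{floer} and
\ref{invariance} to each step. If $H$ displaces $L$, then $CF(H)=0$.
\end{proof}

\section{The class of the diagonal}\label{sec:diagonal}

Let $\mathfrak d\subset R_0$ be the ideal of the diagonal
$\Delta\subset\TT\times\TT$. Since $f\in\mathfrak dA$, the quotient
$A/\mathfrak dA$ is a $B$-module.

\begin{prop}\label{compute}
$\kappa(L)=[A/\mathfrak dA]$.
\end{prop}

\begin{proof}
Take a Weinstein neighborhood of $L$ on which $\omega'=\omega$. Pull a
Morse function on $L$ back to it, cut off, and let $H$ be a
sufficiently small multiple of the result. The chords are the critical
points on $L$, and we choose the homotopies $c_\gamma$ to consist of
constant paths in $L$. The Morse index gives a $\ZZ$-grading
$$
CF(H)=C^{(0)}\oplus\dots\oplus C^{(n)} .
$$
A strip of index one changes this degree by $\mu(\widehat v)-1$.

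The vector field $X_H$ is also the Hamiltonian vector field of $H$ with
respect to $\omega'$. The $\omega'$-energy of a strip is
$$
\tfrac12\lambda\,\mu(\widehat v)+H(\gamma)-H(\gamma')\geq0 .
$$
As $H$ is small, $\mu(\widehat v)\geq0$. Thus $d=d_0+d_1+d_2+\cdots$,
where $d_k$ counts the strips with $\mu(\widehat v)=2k$ and has degree
$2k-1$. This is Oh's decomposition \cite{Oh2} for the monotone
Lagrangian $L\subset(X,\omega')$.

The strips counted by $d_0$ have small energy and stay in the Weinstein
neighborhood. For them $\omega(\widehat v)=0$ and
$\partial_0\widehat v=\partial_1\widehat v$. They form the local Floer
complex, which computes the homology of $L$ \cite{Fl2,Oh2}. Here the
coefficients are in the local system in which $v\in N=\pi_1(L)$ acts by
$x^vy^{-v}$. This action makes $R_0$ a free $\CC[N]$-module, and $A$ is
flat over $R_0$. Since the universal cover of $L$ is contractible, it
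follows that $(C^{(*)},d_0)$ is a free resolution of $A/\mathfrak dA$
over $A$.

Sorting the equation $d^2=f$ by degree gives
$$
d_0d_1+d_1d_0=f,\qquad \sum_{i+j=k}d_id_j=0\quad(k\geq2).
$$
In this situation, with $f$ a non-zero-divisor, the theorem of Shamash
and Eisenbud \cite[Theorem 7.2]{E} states that the modules
$$
F_i=\bigoplus_{j\geq0}C^{(i-2j)}\otimes_AB,
$$
with the differential given by those components of $d$ that map $F_i$
to $F_{i-1}$, form a free resolution of $A/\mathfrak dA$ over $B$. For
even $i>n$, the map $F_{i+1}\to F_i$ is the reduction modulo $f$ of
$d:C_1\to C_0$. So we have an exact sequence
$$
0\to C_0/dC_1\to F_{i-1}\to\dots\to F_0\to A/\mathfrak dA\to0 .
$$
As $i$ is even, the proposition follows.
\end{proof}

To pass from $B$ to a complex variety we use specialization. Let $S$ be
a Noetherian ring and $t\in S$. By the snake lemma, the formula
\begin{equation}\label{eq:sp}
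[M]\mapsto[M/tM]-[\ker(t:M\to M)]
\end{equation}
defines a homomorphism $G_0(S)\to G_0(S/tS)$. It vanishes on modules
that are killed by $t$. By the exact localization sequence
$G_0(S/tS)\to G_0(S)\to G_0(S[t^{-1}])\to0$, it factors through
$G_0(S[t^{-1}])$.

\begin{proof}[Proof of Theorem \ref{obstruction}]
Suppose that $L$ is displaceable. By Corollary \ref{kappaL} and
Proposition \ref{compute}, there is an integer $\nu$ such that
$$
[A/\mathfrak dA]=\nu[B]\quad\text{in }G_0(B).
$$
Put $S=R/(T^{-\ell}f)$, so that $S[T^{-1}]=B$. The reduction of
$T^{-\ell}f$ modulo $T$ is $W_u(x)-W_u(y)\neq0$. Hence $T$ is a
non-zero-divisor on $S$, and $S/TS$ is the coordinate ring of the scheme
$$
Z=\{W_u(x)=W_u(y)\}\subset\TT\times\TT .
$$
The element $T$ is also a non-zero-divisor on $R/\mathfrak dR$. Applying
\eqref{eq:sp} with $t=T$, we get $[\CO_\Delta]=\nu[\CO_Z]$ in $G_0(Z)$.

Let $Y=W_u^{-1}(c)$, which is smooth and which we may assume non-empty.
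The non-constant map $W_u$ is flat, so $W_u(x)-c$ is a non-zero-divisor
on $\CO_Z$ and on $\CO_\Delta$. Applying \eqref{eq:sp} to this element
gives
$$
[\CO_{\Delta_Y}]=\nu[\CO_{Y\times Y}]\quad\text{in }
G_0(Y\times Y)=K_0(Y\times Y),
$$
where $\Delta_Y$ is the diagonal of $Y$. It has codimension
$n-1\geq1$, so a comparison of ranks gives $\nu=0$. The component of
degree $2n-2$ of the Chern character of $\CO_{\Delta_Y}$ is the class
dual to $\Delta_Y$. This class is therefore zero in
$H^{2n-2}(Y\times Y;\QQ)$. Its value on the product of two compact
$(n-1)$-cycles of $Y$ is, up to sign, their intersection number.
\end{proof}

\section{Fibers whose nearest facets are independent}\label{sec:lattice}

\begin{proof}[Proof of Theorem \ref{lattice}]
Let $N'\subset N$ be the sublattice spanned by $v_1,\dots,v_n$. The
functions $t_j=x^{v_j}$ define a finite abelian covering
$\TT\to(\CC^*)^n$, and $W_u=t_1+\dots+t_n$. In particular $W_u$ has no
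critical points. The level set $Y=W_u^{-1}(1)$ is a finite covering of
$$
U=\{t\in(\CC^*)^n\mid t_1+\dots+t_n=1\}.
$$
This is the complement of $n+1$ hyperplanes in general position in
$\PP^{n-1}$, and its Euler characteristic is $(-1)^{n-1}$.

The direct image on $U$ of the constant sheaf $\CC_Y$ is a direct sum
of local systems of rank one, indexed by $N/N'$. The summand $\CL$
belonging to the given vector is spanned by the branches of
$t_1^{\alpha_1}\cdots t_n^{\alpha_n}$. Its monodromies around the $n+1$
hyperplanes are
$$
e^{2\pi i\alpha_1},\ \dots,\ e^{2\pi i\alpha_n},\
e^{-2\pi i(\alpha_1+\dots+\alpha_n)},
$$
and none of these equals $1$.

Near each point of the hyperplanes, $U$ is a product of discs and of at
least one punctured disc. By the K\"unneth formula, $\CL$ has no
cohomology on such a product. Thus $\jmath_!\CL=R\jmath_*\CL$ for the
inclusion $\jmath:U\to\PP^{n-1}$, and
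$H^*_c(U;\CL)\to H^*(U;\CL)$ is an isomorphism. Since $U$ is smooth and
affine, the source vanishes in degrees below $n-1$ and the target in
degrees above $n-1$. The Euler characteristic shows that both have
dimension one in degree $n-1$.

It follows that $H^{n-1}_c(Y;\CC)\to H^{n-1}(Y;\CC)$ is not zero. By
Poincar\'e duality this map is the intersection form of $Y$. Now apply
Theorem \ref{obstruction}.
\end{proof}

\begin{remark}
The hypothesis of Theorem \ref{lattice} says that the simplex with
vertices $0,v_1,\dots,v_n$ is not \emph{thin} in the sense of Gelfand,
Kapranov and Zelevinsky \cite[Chapter 11]{GKZ}.
\end{remark}

\section{Equivariant maps of spheres}\label{sec:spheres}

We now turn to stable displacement. This section and the next are
independent of the preceding ones. Let $G\subset\CC^*$ be the group of
sixth roots of unity, and fix $e\in\{2,4\}$. Let $V$ be $\CC^2$ with the
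action
$$
g\cdot(w_1,w_2)=(g^{-e}w_1,\,g^{-3}w_2),
$$
and let $S(V)$ be its unit sphere. The two characters here have orders
three and two. The following lemma is a known instance of the failure
of the Borsuk--Ulam theorem. It rests on the method of Conner and Floyd
\cite{CF}.

\begin{lemma}\label{spheres}
For every $k\geq1$ there is a smooth $G$-equivariant map
$S^{2k-1}\to S(V)$, where $G$ acts on $S^{2k-1}\subset\CC^k$ by scalar
multiplication.
\end{lemma}

\begin{proof}
The map $(w_1,w_2)\mapsto(w_1^4,w_2^3)$, followed by radial projection,
is an equivariant self-map of $S(V)$ of degree $12$. The action is free
where $w_1w_2\neq0$, so there is a small ball whose six translates are
disjoint. Change the map inside this ball so as to add $-2$ to its
degree, and make the corresponding change in each translate. Since $G$
preserves the orientation, the result is an equivariant map
$\psi:S(V)\to S(V)$ of degree zero. By Hopf's theorem, $\psi$ is
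null-homotopic as an ordinary map.

Give $S^{2k-1}$ a cell structure whose cells are permuted freely by $G$.
An equivariant map certainly exists on the $0$-skeleton. Given one on
the $i$-skeleton, compose it with $\psi$. The composite is
null-homotopic on the boundary of each $(i+1)$-cell. Extend it over one
cell of each orbit, and then over the others by equivariance. This
produces a continuous equivariant map on $S^{2k-1}$. Such a map is a
section of a smooth fiber bundle over $S^{2k-1}/G$, so it can be
smoothed.
\end{proof}

We have no control of the derivatives of these maps as $k$ grows, and
we will need none.

\section{Displacement after one stabilization}\label{sec:stable}

On $T^*T^r$ we use angles $\varphi_j\in\RR/\ZZ$ and momenta $p_j$, and we
write $\zeta_j=\exp(2\pi i\varphi_j)$. The group $G$ acts by
$\zeta_j\mapsto g\zeta_j$ for all $j$. On $T^*S^1$, with angle $\theta$,
it acts trivially. Let $\langle\,\cdot\,,\cdot\,\rangle$ be the real
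inner product of $V$, and put
$$
L_V=\{\pi|w_1|^2=\pi|w_2|^2=1\}\subset V .
$$
This torus lies in the open unit ball.

\begin{theorem}[Stable displacement theorem]\label{stable}
There are an integer $r_0$ and a $G$-invariant Hamiltonian $F$ on
$T^*T^{r_0}\times V\times T^*S^1$ with the following properties.
\begin{enumerate}
\item The time-one map of $F$ moves
$\Lambda=T^{r_0}\times L_V\times S^1$ off itself.
\item For $0\leq t\leq1$, the image of $\Lambda$ at time $t$ lies in the
region where $|w|\leq3$ and $|p_j|\leq\frac12$ for $j=1,\dots,r_0$.
\end{enumerate}
\end{theorem}

Without (2) the statement would be trivial, since we could translate
$V$ by $2(0,\zeta_1^{-3})$.

\begin{proof}
The order in which the choices are made matters.

\smallskip\noindent
\emph{Step 1: functions of one variable.}
Choose closed arcs $I_1\subset\operatorname{int}I_2$ in $S^1$ with
$I_2\neq S^1$. Choose smooth functions $\alpha,\sigma,\tau:S^1\to\RR$
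such that
\begin{itemize}
\item $0\leq\alpha\leq1$, $\alpha=1$ on $I_1$, and $\alpha=0$ outside
$I_2$;
\item $\sigma'>2|\alpha'|$ outside $I_1$;
\item $\tau'\geq0$ and $\sigma'+\tau'>0$ on $I_2$.
\end{itemize}
These exist because $\sigma$ is free to decrease on $I_1$, and $\tau$ is
free to decrease outside $I_2$. Choose a smooth $\rho:\RR\to[0,1]$ with
$\rho=1$ on $(-\infty,\frac18]$ and $\rho=0$ on $[\frac14,\infty)$.
Finally choose a smooth $h:\RR/\ZZ\to\RR$ with $|h'|\leq\frac12$ whose
only critical points are $0$ and $\frac15$. Then
$$
c_0:=\min\{|h'(t)| : |\exp(10\pi it)-1|\geq\tfrac12\}>0 .
$$

\smallskip\noindent
\emph{Step 2: the section.}
Fix an integer $k$ with
\begin{equation}\label{eq:k}
k\,c_0>20\pi\,\max|\tau|\,\max|\rho'| .
\end{equation}
Extend the map of Lemma \ref{spheres} radially to $\CC^k\setminus0$, and
multiply it by a radial cut-off function that vanishes near the origin.
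This gives a smooth $G$-equivariant map $s:\CC^k\to V$ with
\begin{equation}\label{eq:s}
|s|\leq2\ \text{ everywhere},\qquad
|s(\eta)|=2\ \text{ when }|\eta|^2\geq k/8 .
\end{equation}

\smallskip\noindent
\emph{Step 3: the Hamiltonian.}
Let $b$ be a positive integer, to be fixed in Step 5, and put
$r_0=k(b+1)$. Label the angles of $T^{r_0}$ as $\varphi_{ij}$, with
$1\leq i\leq k$ and $0\leq j\leq b$. Define $\eta:T^{r_0}\to\CC^k$ and
$q:T^{r_0}\to\RR$ by
$$
\eta_i=\frac1b\sum_{j=1}^b\zeta_{ij}^{-5},\qquad
q=\frac1b\sum_{i=1}^k\sum_{j=1}^bh(\varphi_{ij}-\varphi_{i0}).
$$
The function $q$ is $G$-invariant. The map $\eta$ is equivariant,
because $g^{-5}=g$ for $g\in G$. Hence
\begin{equation}\label{eq:F}
F=q+\sigma(\theta)+\tau(\theta)\,\rho\bigl(|\eta|^2/k\bigr)
+\alpha(\theta)\,\langle w,s(\eta)\rangle
\end{equation}
is $G$-invariant.

This Hamiltonian does not involve the momenta, and it is affine in $w$.
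So its flow fixes all the angles and moves $w$ along a straight line
with constant speed $\alpha(\theta)|s(\eta)|$. At time $t$ each momentum
has changed, up to sign, by $t$ times the derivative of $F$ in the
corresponding angle, evaluated at the midpoint of the segment traced by
$w$.

\smallskip\noindent
\emph{Step 4: proof of} (1).
Suppose that a point of $\Lambda$ lies on $\Lambda$ again at time one.
Let $\overline w$ be the midpoint of its segment in $V$. Both ends of
the segment lie on $L_V$, so
\begin{equation}\label{eq:short}
|\overline w|<1,\qquad \alpha(\theta)\,|s(\eta)|<2 .
\end{equation}
All momenta have returned to zero. So at $(\varphi,\overline w,\theta)$
we have $\partial F/\partial\varphi_{ij}=0$ for all $i$ and $j$, and
\begin{equation}\label{eq:clock}
0=\frac{\partial F}{\partial\theta}
=\sigma'+\tau'\,\rho\bigl(|\eta|^2/k\bigr)
+\alpha'\,\langle\overline w,s(\eta)\rangle .
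\end{equation}
There are three cases.

Suppose that $\theta\in I_1$. Then $\alpha=1$ and $\alpha'=0$. By
\eqref{eq:short} and \eqref{eq:s} we have $|\eta|^2<k/8$. The right side
of \eqref{eq:clock} is therefore $\sigma'+\tau'>0$, a contradiction.

Suppose that $\theta\in I_2\setminus I_1$. Then $\tau'\geq0$, and the
right side of \eqref{eq:clock} is at least $\sigma'-2|\alpha'|>0$, again
a contradiction.

Suppose that $\theta\notin I_2$. Then $\alpha=\alpha'=0$ and
$\sigma'>0$. So \eqref{eq:clock} forces $\rho(|\eta|^2/k)\neq0$, and
$|\eta|^2<k/4$. Choose $i$ with $|\eta_i|<\frac12$. Then
$|\eta_i-\zeta_{i0}^{-5}|>\frac12$, so there is a $j\geq1$ with
$|\zeta_{ij}^{-5}-\zeta_{i0}^{-5}|>\frac12$. For these indices
$$
\Bigl|\frac{\partial q}{\partial\varphi_{ij}}\Bigr|
=\frac1b\,|h'(\varphi_{ij}-\varphi_{i0})|\geq\frac{c_0}{b}.
$$
On the other hand $|\eta_i|\leq1$ and
$|\partial\eta_i/\partial\varphi_{ij}|=10\pi/b$, so by \eqref{eq:k}
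$$
\Bigl|\tau\,\frac{\partial}{\partial\varphi_{ij}}
\rho\bigl(|\eta|^2/k\bigr)\Bigr|
\leq\frac{20\pi\max|\tau|\max|\rho'|}{kb}<\frac{c_0}{b}.
$$
The last term of \eqref{eq:F} is absent, since $\alpha=0$. Hence
$\partial F/\partial\varphi_{ij}\neq0$, which is the final
contradiction. So (1) holds for every value of $b$.

\smallskip\noindent
\emph{Step 5: proof of} (2).
The point $w$ starts in the unit ball and has speed at most two, so
$|w|\leq3$. The difference $F-q$ is a smooth function of
$(\eta,w,\theta)$ which does not depend on $b$, and $\eta$ stays in the
unit polydisc. Hence there is a constant $C$, independent of $b$, such
that for $|w|\leq3$
$$
\Bigl|\frac{\partial F}{\partial\varphi_{ij}}\Bigr|\leq\frac Cb
\quad(j\geq1),\qquad
\Bigl|\frac{\partial F}{\partial\varphi_{i0}}\Bigr|
=\Bigl|\frac{\partial q}{\partial\varphi_{i0}}\Bigr|\leq\frac12 .
$$
Any $b\geq2C$ gives (2).
\end{proof}

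\section{Examples: projective bundles}\label{sec:examples}

In this section we prove Theorem \ref{main}. Put $r=n-2$, and choose
$e\in\{2,4\}$ so that
\begin{equation}\label{eq:e}
r-e-3\not\equiv0\pmod6 .
\end{equation}

\subsection{The manifold}
Consider $\CC^r\times\CC^4$ with coordinates $z_1,\dots,z_r$ and
$w_0,\dots,w_3$. For $a_1,a_2>0$, let $X$ be its symplectic reduction by
the two-torus with moment map equations
\begin{equation}\label{eq:level}
\begin{gathered}
\sum_{j=1}^r\pi|z_j|^2-e\,\pi|w_1|^2-3\pi|w_2|^2-6\pi|w_3|^2=a_1,\\
\pi|w_0|^2+\pi|w_1|^2+\pi|w_2|^2+\pi|w_3|^2=a_2 .
\end{gathered}
\end{equation}
On this level set neither $z$ nor $w$ vanishes, so the action is free.
The quotient is the bundle of lines in
$\CO\oplus\CO(-e)\oplus\CO(-3)\oplus\CO(-6)$ over $\PP^{r-1}$, and it has
complex dimension $n$. The first Chern class corresponds to
$(a_1,a_2)=(r-e-9,\,4)$. So $X$ is Fano when $r>e+9$.

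The facet functions of the polytope are $\pi|z_j|^2$ and $\pi|w_i|^2$.
Denote the corresponding normals by $v_1,\dots,v_r$ and
$v'_0,\dots,v'_3$. The linear relations among them are generated by
\begin{equation}\label{eq:relations}
v_1+\dots+v_r=e\,v'_1+3v'_2+6v'_3,\qquad v'_0+v'_1+v'_2+v'_3=0 .
\end{equation}

Let $M>1$ be a constant, to be fixed below independently of $r$. Assume
that $r>6M+e+3$, and take
$$
a_1=r-e-3-6M,\qquad a_2=2M+2 .
$$
Then $X$ is Fano. For $t$ near $1$, let $L_t$ be the fiber on which
$$
\pi|z_1|^2=\dots=\pi|z_r|^2=\pi|w_1|^2=\pi|w_2|^2=t .
$$
These fibers lie over a segment. On $L_1$ we have
$\pi|w_0|^2=\pi|w_3|^2=M$.

\subsection{The fibers are not displaceable}
For $t$ near $1$, the nearest facets are those with normals
$v_1,\dots,v_r,v'_1,v'_2$. By \eqref{eq:relations} these $n$ vectors are
linearly independent, and the lattice contains
$$
v'_3=\frac16(v_1+\dots+v_r)-\frac e6\,v'_1-\frac12\,v'_2 .
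$$
None of the coefficients is an integer. Their sum $(r-e-3)/6$ is not an
integer either, by \eqref{eq:e}. Theorem \ref{lattice} shows that $L_t$
is not displaceable.

\subsection{The fibers are stably displaceable}
Let $X^\circ\subset X$ be the open set where $w_0w_3\neq0$. There we can
use the two-torus to make $w_0$ and $w_3$ real and positive. The
subgroup that preserves this condition is $G$, acting by scalars on $z$
and as in section \ref{sec:spheres} on $(w_1,w_2)\in V$. Thus $X^\circ$
is symplectomorphic to $\Omega/G$. Here $\Omega\subset\CC^r\times V$ is
the open set, with the standard form, on which the values of
$\pi|w_0|^2$ and $\pi|w_3|^2$ determined by \eqref{eq:level} are
positive.

Where $z_j\neq0$, write $\zeta_j=z_j/|z_j|$ and $p_j=\pi|z_j|^2-1$. These
are the coordinates of section \ref{sec:stable} on the part of $T^*T^r$
where all $p_j>-1$. The full preimage of $L_1$ in $\Omega$ is
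$T^r\times L_V$.

Let $r_0$ and $F$ be as in Theorem \ref{stable}, and suppose that
$r\geq r_0$. Consider the compact set $\mathcal K\subset T^*T^r\times V$
defined by
$$
|p_j|\leq\tfrac12\ \ (j\leq r_0),\qquad p_j=0\ \ (j>r_0),\qquad
|w_1|^2+|w_2|^2\leq9 .
$$
The equations \eqref{eq:level} can be written as
\begin{align*}
6(\pi|w_3|^2-M)&=\sum_jp_j-e(\pi|w_1|^2-1)-3(\pi|w_2|^2-1),\\
\pi|w_0|^2-M&=-(\pi|w_3|^2-M)-(\pi|w_1|^2-1)-(\pi|w_2|^2-1).
\end{align*}
So on $\mathcal K$ both $\pi|w_3|^2$ and $\pi|w_0|^2$ differ from $M$ by
at most a constant that depends only on $r_0$. We fix $M>1$ larger than
this constant. Then $\mathcal K\subset\Omega$.

Regard $F$ as a function on $T^*T^r\times V\times T^*S^1$ that does not
depend on the last $r-r_0$ angles. Its time-one map moves
$T^r\times L_V\times S^1$ off itself, and the trace of the isotopy is a
compact subset of $\mathcal K\times T^*S^1$. Multiply $F$ by a
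$G$-invariant function that equals one near this trace, and has compact
support in the part of $\Omega\times T^*S^1$ where all $z_j\neq0$. The
product descends to a compactly supported Hamiltonian on
$X^\circ\times T^*S^1$. Extended by zero, it displaces $L_1\times S^1$ in
$X\times T^*S^1$. By compactness, the same Hamiltonian displaces
$L_t\times S^1$ for all $t$ near $1$.

The constants $r_0$ and $M$ depend only on $e$, which takes two values.
So the construction applies to every sufficiently large $n$. This
completes the proof of Theorem \ref{main}. \qed

\section{Discussion: the two kinds of displaceability}

It is instructive to see why Floer cohomology misses these fibers. A
critical point of the leading potential over a field gives a linear
relation, over that field, among the normals of the nearest facets, in
which every coefficient is non-zero. By \eqref{eq:relations} these
normals are independent except in characteristics two and three. In
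characteristic two their only relation omits $v'_1$, and in
characteristic three it omits $v'_2$. Thus each of the two primes
accounts for part of the fiber, and neither accounts for all of it. The
class $\kappa(L)$ is detected by a character of order six, which involves
both primes at once.

It is equally clear why the new obstruction does not survive
stabilization. Adding a circle that bounds no discs replaces the level
set $Y$ by $Y\times\CC^*$, and the intersection form of $Y\times\CC^*$ is
zero.

We have not classified the displaceable fibers. In particular we do not
know whether a stably displaceable fiber with $\kappa(L)=0$ must be
displaceable. Nor do we know the least dimension in which Theorem
\ref{main} holds. Our bound depends on the derivatives of the map in
Lemma \ref{spheres}, and we have made no attempt to estimate it.

\end{document}
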